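# Exponential growth of the vorticity gradient for smooth compactly supported Euler flows on the flat cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a solution of the two-dimensional Euler equation on $\mathbb R\times\mathbb T$, with finite energy and $C_c^\infty$ vorticity, whose vorticity gradient grows at least exponentially for all time. The growth holds in $L^p$ for every $p>1$.

## 1. Introduction

We consider
$$\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(\partial_2,-\partial_1).$$
For smooth solutions, $\|\nabla\omega\|_\infty$ grows at most double exponentially. This rate is attained at a solid boundary [KS, Z2]. On flat surfaces without boundary, the best lower bounds I know are the following.

* Denisov [D1] found smooth data on $\mathbb T^2$ with $T^{-2}\int_0^T\|\nabla\omega\|_\infty dt\to\infty$. He also obtained faster growth on finite time intervals [D1, D2].
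* Jeong, Yao and Zhou [JYZ] proved $\int_0^\infty\|\nabla\omega\|_\infty^{-1}dt<\infty$, hence $\limsup\|\nabla\omega\|_\infty/(t\log t)=\infty$. This holds for an open set of data on $\mathbb T^2$ and for some data in $C_c^\infty(\mathbb R^2)$. It is the best known rate for smooth compactly supported vorticity.
* Zlatoš [Z1] obtained exponential growth on $\mathbb T^2$ for $C^{1,\alpha}$ data, $\alpha<1$. For smooth data his result concerns $\nabla^2\omega$.
* Chen and Zhang [CZ] constructed smooth finite-energy solutions on $\mathbb R^2$, with noncompact support, exceeding any prescribed rate $e^{o(t)}$ along a sequence and $e^{ct/\log_*t}$ at all large times. Their lower bounds do not reach $e^{ct}$. They also obtained double exponential growth with infinite energy and unbounded velocity.
* Alazard and Said [AS] proved that unbounded growth is generic.

We reach the exponential rate with smooth compactly supported data.

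**Theorem.** Let $\mathcal C=\mathbb R\times(\mathbb R/2\pi\mathbb Z)$. There are $c,\beta>0$ and $\omega_0\in C_c^\infty(\mathcal C)$, odd in $x_2$, whose global smooth finite-energy solution satisfies, for every $t\ge0$,
$$\|\nabla\omega(t)\|_{L^\infty}\ge ce^{\beta t}.$$
More generally, for $1<p\le\infty$ and $0<\alpha\le1$,
$$\|\nabla\omega(t)\|_{L^p}\ge ce^{(1-1/p)\beta t},\qquad [\omega(t)]_{C^\alpha}\ge ce^{\alpha\beta t}.$$

To my knowledge, this is the first smooth finite-energy solution on a flat surface without boundary whose vorticity gradient is shown to grow exponentially. For smooth compactly supported data, even the rate $t^{1+\delta}$ was unknown.

The domain is periodic in one variable, whereas that of [D1] is periodic in both. I do not obtain the same statement on $\mathbb T^2$ or $\mathbb R^2$. The proof needs shed vorticity to escape to infinity, and it needs the Biot–Savart kernel to decay exponentially.

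**Idea of the proof.** Following Denisov, we place a bump of vorticity, the *marker*, at a saddle. As in [CJ, JYZ, CZ], the saddle is the rear stagnation point of a travelling dipole. Denisov remarked that a prescribed hyperbolic flow in the plane allows much better estimates. In a true Euler flow, the obstacle is that the marker returns along the separatrix and may destroy the hyperbolicity.

We prevent this with a second, slightly faster dipole ahead of the first. It makes the region trapped by the first dipole shrink forever. The returning marker then passes outside the saddle and is lost downstream. The shrinking rate is only $e^{-\mu t}$, so all other disturbances must decay faster. We arrange this by solving for the vortex cores from $t=+\infty$, as in [DDMP], while transporting the marker forward in time.

## 2. The kernel

By odd symmetry we work in $\Sigma=\mathbb R\times[0,\pi]$. Its Dirichlet Green function is
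$$G(x,y)=\frac1{4\pi}\log\frac{k_+}{k_-}=\sum_{n\ge1}\frac{e^{-n|x_1-y_1|}}{\pi n}\sin nx_2\sin ny_2,\tag{1}$$
where $k_\pm=\cosh(x_1-y_1)-\cos(x_2\pm y_2)$. Put $K=\nabla^\perp G$, $N(x)=-\frac1{2\pi}\log|x|$ and $H(x,y)=G(x,y)-N(x-y)$. Then $H(x,x)=\frac1{2\pi}\log(2\sin x_2)$.

For bounded $m$, the field $Km$ is bounded, log-Lipschitz, divergence free and tangent to $\partial\Sigma$. Moreover,
$$|\nabla_xG|\le Ce^{-|x_1-y_1|}(1+|x-y|^{-1}),\qquad |\partial_{x_1}G|\le\frac{Cx_2}{|x-y|^2}.\tag{2}$$
For the second bound, write $|\partial_{x_1}G|=|\sinh(x_1-y_1)|\sin x_2\sin y_2/(2\pi k_+k_-)$ and use $|\sinh(x_1-y_1)|\sin y_2\le Ck_+$.

The function $G$ decreases in $|x_1-y_1|$ and is dominated by the half-plane Green function. Hence
$$\int_{\mathbb R}|\partial_{x_1}G|\,dx_1=\int_{\mathbb R}|\partial_{x_1}G|\,dy_1\le\frac1\pi\log\frac{x_2+y_2}{|x_2-y_2|}.$$
Integrating in $y_2$, respectively $x_2$, and scaling gives
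$$\|(Km)_2\|_\infty\le Cd\|m\|_\infty\quad\text{if }\operatorname{supp}m\subset\{x_2\le d\},\tag{3}$$
$$\int x_2^{-3/2}|(Km)_2|\,dx\le C\int x_2^{-1/2}|m|\,dx.\tag{4}$$

## 3. A dipole whose separatrix opens outward

### 3.1. A radial profile

Fix $F\in C^\infty(\mathbb R)$ with $F=0$ on $(-\infty,0]$ and $F>0$ on $(0,\infty)$. Let $\Psi_0$ be the radial solution of $-\Delta\Psi_0=F(\Psi_0)$ with $\Psi_0(0)=1$. The function $r\Psi_0'$ is negative and nonincreasing for $r>0$. Thus $\Psi_0\to-\infty$ and $F(\Psi_0)\in C_c^\infty(\mathbb R^2)$. Put $\Gamma=\int F(\Psi_0)$ and $B=\{\Psi_0\ge-3\}$.

**Lemma 1.** Let $h$ be a smooth solution of $-\Delta h=F'(\Psi_0)h$ on $\mathbb R^2$ whose angular modes $h_n(r)$ decay at infinity for $|n|\ge2$. Then these modes vanish. The modes $n=\pm1$ form a combination of $\partial_1\Psi_0$ and $\partial_2\Psi_0$. If also $h(0)=0$ and $\nabla h(0)=0$, then $h=0$.

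*Proof.* The regular solutions of each mode equation form a one-dimensional space. For $n=0$ they are determined by their value at $0$. For $|n|=1$ they are multiples of $\Psi_0'$, and $\Psi_0''(0)\ne0$. For $|n|\ge2$, the quotient $g=h_n/\Psi_0'$ vanishes at $0$ and at $\infty$, and solves
$$-(r\Psi_0'^2g')'+(n^2-1)r^{-1}\Psi_0'^2g=0.$$
The maximum principle gives $g=0$. ∎

### 3.2. The point vortex

Let $b=\pi/3$, $P=(0,b)$, $W(s)=\frac\Gamma{4\pi}\cot s$ and $V^0=W(b)$. Define
$$\psi^0=\Gamma G(\cdot,P)-V^0x_2,\qquad U^0=\nabla^\perp\psi^0.$$
With $z=x_1+ix_2$, formula (1) gives
$$U^0_1-iU^0_2=V^0\,\frac{7-2\cosh z}{2\cosh z-1}.$$
The only zeros in $\Sigma$ are $(\pm a^0,0)$, where $\cosh a^0=7/2$. There $DU^0=\pm\lambda^0\operatorname{diag}(-1,1)$, with $\lambda^0=\frac{\sqrt5}2V^0$.

The function $\psi^0/x_2$ is smooth on $\Sigma\setminus\{P\}$ and has $0$ as a regular value. It is positive near $P$, and negative for large $|x_1|$ and for $x_2=\pi$. Its zero set therefore contains an arc joining the two saddles. This arc is an orbit $\gamma^0(\tau)$ from $(a^0,0)$ to $(-a^0,0)$, and $\gamma_2^0(\tau)\le Ce^{-\lambda^0|\tau|/2}$.

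Let $f=e^{x_1}\sin x_2$. For $\mu>0$ define $\xi\in\mathbb R^2$ and $\phi^0$ by
$$-\mu\xi=W'(b)\xi_2e_1+(\cos b,-\sin b),\qquad \phi^0=f+\Gamma\xi\cdot\nabla_yG(\cdot,P).\tag{5}$$
This is the linear response of the vortex to the external stream function $e^{-\mu t}f$. Consider the Melnikov integral
$$\mathcal M^0=-\mu\int_{\mathbb R}e^{-\mu\tau}\phi^0(\gamma^0(\tau))\,d\tau .$$
Since $\Gamma\partial_{y_1}G(\gamma^0,P)=\dot\gamma_2^0$, an integration by parts gives
$$\mathcal M^0=-\int_{\mathbb R}e^{-\mu\tau}\Big[\mu(f-x_2\cos b)+\sin b\,\big(\Gamma\partial_{y_2}G(x,P)-W'(b)x_2\big)\Big]_{x=\gamma^0(\tau)}d\tau .$$
Here $W'(b)<0$, and
$$\partial_{y_2}G(x,P)=\frac{\sin x_2\,(\cosh x_1\cos b-\cos x_2)}{2\pi k_+k_-}.$$
On $\gamma^0$, the equation $\psi^0=0$ reads
$$\frac{\sin x_2\sin b}{\cosh x_1-\cos x_2\cos b}=\tanh\Big(\frac{x_2\cot b}2\Big).$$
Since $\tanh s\le s$, this implies
$$\cosh x_1\cos b-\cos x_2\ge\sin^2b\,\Big(\frac{2\sin x_2}{x_2}-\cos x_2\Big)>0.$$
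So $\mathcal M^0$ has a negative limit as $\mu\downarrow0$. **Fix $0<\mu\le V^0/1000$ with $\mathcal M^0<0$.**

### 3.3. A smooth core

Desingularization of point vortices is classical; see [SV]. We give a short proof of the version we need. For small $\eta$, we seek $c_1,c_2\in\mathbb R$ and $\Psi\in C^{2,1/2}(B)$, even in $y_1$, with $\Psi(0)=1$, $\partial_2\Psi(0)=0$ and
$$\Psi(y)=\int_B\big[N(y-y')+H(P+\eta y,P+\eta y')\big]F(\Psi(y'))\,dy'+c_1-c_2y_2 .$$
At $\eta=0$ there is a solution with $\Psi=\Psi_0$ and $c_2=0$. The linearization there is Fredholm of index zero, and it is injective by Lemma 1. The implicit function theorem gives solutions with $\Psi\to\Psi_0$ as $\eta\to0$. They are smooth inside $B$ by elliptic regularity.

Define $\omega^*(P+\eta y)=\eta^{-2}F(\Psi(y))$, extended by zero, and put
$$V=c_2/\eta,\qquad\psi=G\omega^*-Vx_2,\qquad U=\nabla^\perp\psi.$$
Then $\psi(P+\eta y)-\Psi(y)$ is constant on $B$. Hence $U\cdot\nabla\omega^*=0$ and $\int\omega^*U=0$. The latter identity gives
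$$V\int\omega^*=\iint\partial_{x_2}H(x,y)\,\omega^*(x)\omega^*(y)\,dx\,dy,$$
so $V\to V^0$. Therefore $U\to U^0$ uniformly with all derivatives away from $P$.

For small $\eta$ the geometry of §3.2 persists:

* $U_1(x_1,0)$ is positive for $|x_1|<a$ and negative for $|x_1|>a$, where $a\to a^0$.
* $DU(\pm a,0)=\pm\lambda\operatorname{diag}(-1,1)$, and $\lambda,V\ge500\mu$.
* The regular level set $\{\psi/x_2=0\}$ contains an orbit $\gamma$ from $(a,0)$ to $(-a,0)$. It converges to $\gamma^0$, and $\gamma_2(\tau)\le Ce^{-\lambda|\tau|/2}$ uniformly in $\eta$.

Define the nested sets
$$D'=P+\eta\{\Psi\ge-1\},\qquad D=P+\eta\{\Psi\ge-2\},\qquad D^+=P+\eta B.$$
They are disjoint from $\gamma$ and from $\partial\Sigma$.

Let $\Phi_s$ be the flow of $U$. The only critical point of $\Psi$ is a nondegenerate maximum, so the other orbits in $D$ are periodic with bounded periods. After one period, $D\Phi$ fixes the vector $U$ and has determinant one, so it is unipotent. Hence $|D\Phi_s|\le C(1+|s|)$ on $D$. By the variational equations, all higher derivatives grow at most polynomially.

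### 3.4. The linear response

Define
$$E(s)z=(Kz\cdot\nabla\omega^*)\circ\Phi_s,\qquad\widehat E(\sigma)=\int_0^\infty e^{-\sigma s}E(s)\,ds\quad(\operatorname{Re}\sigma>0).$$
The operator $E(s)$ maps $H^k(D)$ to $H^{k+1}(D)$ with polynomially growing norm. Its values are supported in $\operatorname{supp}\omega^*$. So $\widehat E$ is a holomorphic family of compact operators on $L^2(D)$. The derivative $E'(s)$ is uniformly bounded on $L^2(D)$, and integration by parts gives
$$\|\widehat E(\sigma)\|\le C_\nu/|\sigma|\qquad(\operatorname{Re}\sigma\ge\nu>0).\tag{6}$$

**Lemma 2.** For small $\eta$ there is a smooth $\zeta$, supported in $\operatorname{supp}\omega^*$, such that $\phi=f+G\zeta$ satisfies
$$(U\cdot\nabla-\mu)\zeta+\nabla^\perp\phi\cdot\nabla\omega^*=0,\tag{7}$$
$$\mathcal M:=\int_{\mathbb R}e^{-\mu\tau}(\nabla^\perp\phi\cdot\nabla\psi)(\gamma(\tau))\,d\tau<0.\tag{8}$$

*Proof.* First take any smooth real solution of (7) with this support and with $\phi=\kappa f+G\zeta$, where $\kappa\ge0$. Put
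$$Z(y)=\eta^3\zeta(P+\eta y),\qquad \Theta(y)=Z(y)-\eta F'(\Psi(y))\,\phi(P+\eta y).$$
Equation (7) becomes $\nabla^\perp\Psi\cdot\nabla\Theta=\mu\eta^2Z$. Hence $Z$ is orthogonal to $\Theta$ and to every function of $\Psi$. In particular $\int Z=0$, so on $B$
$$\eta\phi(P+\eta y)=N*Z+O\big(\eta(\kappa+\|Z\|_2)\big).$$
Let $\Xi=\int x\zeta\,dx=\int yZ\,dy$. We claim that, uniformly for small $\eta$,
$$\|Z\|_2\le C(|\Xi|+\kappa).\tag{9}$$

Otherwise there is a sequence $\eta\to0$ with $\|Z\|_2=1$, $|\Xi|+\kappa\to0$ and $Z\rightharpoonup Z_0$. Then $N*Z\to h:=N*Z_0$ uniformly on $B$. From $Z\perp\Theta$ we get $\int F'(\Psi_0)hZ_0=1$, so $Z_0\ne0$.

In the limit, $Z_0-F'(\Psi_0)h$ is radial. Both $Z_0$ and $h$ have zero angular means, so $Z_0=F'(\Psi_0)h$. By Lemma 1, $Z_0=e\cdot\nabla F(\Psi_0)$ for some $e\in\mathbb R^2$. But then $0=\int yZ_0=-\Gamma e$, a contradiction. This proves (9).

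Now multiply (7) by $x$ and integrate:
$$-\mu\Xi=\int\zeta K\omega^*+\int\omega^*K\zeta+\kappa\int\omega^*\nabla^\perp f.$$
The contributions of $N$ to the first two terms cancel. Expand the contributions of $H$ at $(P,P)$, using $\int\zeta=0$ and $\Gamma(\nabla_x^\perp H)(x,x)=W(x_2)e_1$. With (9), this gives, as $\eta\to0$,
$$-\mu\Xi=W'(b)\Xi_2e_1+\kappa\Gamma(\cos b,-\sin b)+o(|\Xi|+\kappa).$$
If $\kappa=0$, this forces $\Xi=0$, hence $\zeta=0$. So $I-\widehat E(\mu)$ is injective and therefore invertible. We can thus solve
$$\zeta=\int_0^\infty e^{-\mu s}\big(\nabla^\perp(f+G\zeta)\cdot\nabla\omega^*\big)\circ\Phi_s\,ds.\tag{10}$$
The solution is smooth because $\widehat E(\mu)$ gains a derivative, and it satisfies (7) with $\kappa=1$.

Comparison with (5) shows that $\Xi\to\Gamma\xi$. Together with (9), this gives $\phi\to\phi^0$ in $C^1_{\rm loc}(\Sigma\setminus\{P\})$. Finally, $\nabla^\perp\phi\cdot\nabla\psi=-U\cdot\nabla\phi$ and $\phi(\gamma)=O(\gamma_2)$. Integration by parts and dominated convergence give
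$$\mathcal M=-\mu\int e^{-\mu\tau}\phi(\gamma)\,d\tau\to\mathcal M^0<0.\qquad∎$$

**We now fix $\eta$.**

## 4. Solving for a core from infinity

Let $v$ be a continuous vector field with $\|v(t)\|_{C^{1,1/2}(D)}\le C_1e^{-\nu t}$ for $t\ge t_0$, where $\nu>0$. Let $X(s;t,x)$ be the flow of $U+v$. If $t_0$ is large, depending on $C_1$ and $\nu$, then $\psi$ varies by less than $1/2$ along forward trajectories from $D'$. These trajectories therefore stay in $D$. For $x\in D'$ define
$$\mathcal Sv(t,x)=\int_t^\infty(v\cdot\nabla\omega^*)(s,X(s;t,x))\,ds,$$
$$\mathcal Tv(t,x)=\int_t^\infty(v\cdot\nabla\omega^*)(s,\Phi_{s-t}x)\,ds.$$
Both vanish near $\partial D'$, and we extend them by zero.

**Lemma 3.**

1. The function $\omega^*+\mathcal Sv$ is transported by $U+v$.
2. The functions $\mathcal Sv$, $\mathcal Tv$ and their first derivatives in $(t,x)$ are bounded by $Ce^{-\nu t}$. Also $\|(\mathcal Sv-\mathcal Tv)(t)\|_{C^{1/2}}\le Ce^{-3\nu t/2}$. Here $C$ depends only on $C_1$ and $\nu$.
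3. If $v=O(e^{-\nu t})$ in $C^{k,1/2}(D)$ with $k\ge1$, then so is $\mathcal Sv$.

*Proof.* Part 1 follows from $(\partial_t+(U+v)\cdot\nabla)\mathcal Sv=-v\cdot\nabla\omega^*$.

Given $\sigma>0$, choose $\tau$ with $|D\Phi_\tau|\le\frac12e^{\sigma\tau}$ on $D$. For large $t$ we then have $|DX(t+\tau;t)|\le e^{\sigma\tau}$ along the trajectories considered. Iterating gives
$$|DX(s;t)|\le C_\sigma e^{\sigma(s-t)}\qquad(s\ge t\ge t_0).$$
Higher derivatives and Hölder differences of $X$ solve the linearized equation, with sources bounded by polynomials in lower-order ones. By induction they obey the same bound for every $\sigma>0$, up to the regularity of $v$. Taking $\sigma$ small proves part 3 and the spatial bounds on $\mathcal Sv$ and $\mathcal Tv$. The transport equations then bound the time derivatives.

Finally,
$$(\partial_t+(U+v)\cdot\nabla)(\mathcal Sv-\mathcal Tv)=-v\cdot\nabla\mathcal Tv.$$
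Integrating from infinity gives $|\mathcal Sv-\mathcal Tv|\le Ce^{-2\nu t}$. Interpolation with the $C^1$ bound completes part 2. ∎

**Lemma 4.** The following holds for all but countably many $\nu>0$. Let $\nu'>\nu$. Let $g$ be continuous and supported in $D'$, with $\|g(t)\|_{C^{1/2}}\le e^{-\nu't}$ for $t\ge t_0$. Then
$$z-\mathcal TKz=g\qquad(t\ge t_0)$$
has a continuous solution $z=\mathcal Rg$, supported in $D'$, with
$$\|z(t)\|_{C^{1/2}}\le Ce^{-(\nu'-\nu)t_0}e^{-\nu t}.$$
The constant is independent of $t_0$. The map $\mathcal R$ is linear and bounded for the norm $\|e^{\nu t}\cdot\|_{L^2_tL^2_x}$.

*Proof.* By (6) and the analytic Fredholm theorem, $I-\widehat E(\sigma)$ is invertible outside a discrete subset of the right half-plane. Choose $\nu$ so that the line $\operatorname{Re}\sigma=\nu$ avoids this set. By (6), the inverse is uniformly bounded on that line.

Write $\mathcal Bz(t)=\mathcal TKz(t)=\int_0^\infty E(s)z(t+s)\,ds$. By Plancherel's theorem, $I-\mathcal B$ is invertible on $e^{-\nu t}L^2(\mathbb R;L^2(D))$. Extend $g$ by zero to $t<t_0$ and put $z=(I-\mathcal B)^{-1}g$. Then $\|e^{\nu t}z\|_{L^2L^2}\le Ce^{-(\nu'-\nu)t_0}$.

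Now write $z=g+\mathcal Bg+\mathcal B^2z$. For $t\ge t_0$, the first two terms are $O(e^{-\nu't})$ in $C^{1/2}$. By Young's inequality, $\mathcal B$ maps weighted $L^2_tL^2_x$ to weighted $L^2_tH^1_x$, and the latter to weighted $L_t^\infty H_x^2$. Since $H^2\subset C^{1/2}$, the bound follows. Continuity and the support property follow from $z=g+\mathcal Bz$. ∎

Put $\theta=1+\mu/V$. The dipole $\theta\omega^*$ travels with speed $V+\mu$. Both lemmas apply with $(\theta\omega^*,\theta U)$ in place of $(\omega^*,U)$, giving operators $\mathcal S_\theta,\mathcal T_\theta,\mathcal R_\theta$. Fix admissible exponents
$$\nu_1\in(\mu,\tfrac32\mu)\ \text{ for }\mathcal R,\qquad\nu_2\in(\tfrac23\mu,\mu)\ \text{ for }\mathcal R_\theta.$$

## 5. The fixed point problem

### 5.1. Geometry

Choose $L>a+2$ so that $\gamma\cup D^+\subset\{|x_1|<L-1\}$ and $U_1\le-V/2$ for $x_1\le-L$.

Choose $r$ so small that the box $Q=\{|x_1+a|\le r,\ 0\le x_2\le r\}$ avoids $D^+$ and, in $Q$,
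$$U_2\le-\tfrac34\lambda x_2,\qquad\pm U_1\ge\lambda r/4\ \text{ where }\pm(x_1+a)\ge r/2.\tag{11}$$
In particular, $\psi\ge cx_2$ on the right side of $Q$ and $\psi\le-cx_2$ on its left side.

Put $Y=x_2e^{-\Lambda(x_1-a)^2}$. On $x_2=0$, the quotient $(U\cdot\nabla Y)/Y$ equals $-\partial_1U_1+2\Lambda(a-x_1)U_1$. For large $\Lambda$ this is at least $0.9\lambda$ on $[-a+r,a+1]$. We can therefore choose $y_0$ so small that the corridor
$$R=\{-a+r\le x_1\le a+1,\ 0\le Y\le y_0\}$$
has the following properties:

* It avoids $D^+$, and $U\cdot\nabla Y\ge\frac34\lambda Y$ in $R$.
* The field $U$ points strictly inward on both lateral sides.
* Its top meets $\{\psi=0\}$ at exactly one point, which lies on $\gamma$.

We reparametrize $\gamma$ so that this point is $\gamma(0)$. This preserves the sign of $\mathcal M$.

### 5.2. The unknowns

We will choose $\varepsilon\in(0,1)$ small and then $t_0$ large. Until §7, constants are independent of $\varepsilon$, $t_0$ and the unknowns. The symbol $o(1)$ refers to $t_0\to\infty$, uniformly in the unknowns and the particle considered. Set
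$$d(t)=e^{-40\mu t},\qquad\ell(t)=e^{-2\mu t}.$$

Let $\mathcal K$ be the set of triples $(z_1,z_2,m)$ of continuous functions on $[t_0,\infty)\times\Sigma$ such that, for every $t$:

* **(Z)** $\operatorname{supp}z_j\subset D'$ and $\|z_j\|_{C^{1/2}}\le e^{-\nu_jt}$.
* **(M0)** $0\le m\le\varepsilon$, and $m=0$ on $D^+\cup\{x_1\ge L\}$.
* **(M1)** $\int me^{x_1}dx\le e^{-8\mu t}$.
* **(M2)** $m=0$ on $\{|x_1+a|<r,\ d(t)<x_2<\ell(t)\}$.
* **(M3)** $\int m^\flat x_2^{-1/2}dx\le e^{-20\mu t}$, where $m^\flat=m\mathbf 1_{\{x_1>-a,\ x_2<\ell(t)\}}$.

This set is nonempty, convex and closed under locally uniform convergence.

Let $q(t)=(\mu t+c_*)e_1$, where $e^{c_*}=\frac\theta\pi\int e^{-y_1}\sin y_2\,\omega^*dy$. We work in the frame moving with speed $V$. To a triple in $\mathcal K$ we associate
$$\omega=\omega^*+e^{-\mu t}\zeta+z_1+(\theta\omega^*+z_2)(t,x-q(t))+m,\qquad u=K\omega-Ve_1.\tag{12}$$
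The velocity perturbations seen by the two cores are
$$v=u-U,\qquad w(t,x)=u(t,x+q(t))-\mu e_1-\theta U(x).$$

### 5.3. Velocity estimates

By (1) and the choice of $c_*$,
$$v=e^{-\mu t}\nabla^\perp\phi+Kz_1+\rho+Km,\qquad\|\rho\|_{C^k(|x_1|\le L)}\le C_ke^{-3\mu t/2}.\tag{13}$$
Here $\rho$ is the field of the second core minus $e^{-\mu t}\nabla^\perp f$. Each term in (13) has vanishing second component on $x_2=0$. Hence $v^c=v-Km$ satisfies
$$|v^c|\le Ce^{-\mu t}\ \ (x_1\le L),\qquad|v_2^c|\le Ce^{-\mu t}x_2\ \ (|x_1|\le L).\tag{14}$$

Let $0\le m'\le m$. Splitting the Biot–Savart integral at distance $e^{-4\mu t}$ and using (2) and (M1), we get
$$|Km'|\le C\varepsilon\ \text{ on }\Sigma,\qquad|Km'|\le Ce^{-4\mu t}\ \text{ for }x_1\ge-L.\tag{15}$$

Suppose in addition that $|x_1|\le L$ and that $m'$ vanishes on the open half-disc of radius $\ell(t)$ about $(x_1,0)$. Then
$$|(Km')_2(x)|\le Ce^{-2\mu t}x_2.\tag{16}$$
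For $x_2\ge\ell/2$ this follows from (15). For $x_2<\ell/2$, (2) and (M1) give the bound $Cx_2\ell^{-2}e^{-8\mu t}$; here we use that $|\partial_{x_1}G|\le Cx_2e^{-|x_1-y_1|}$ for $|x_1-y_1|\ge1$, by (1).

### 5.4. The map

Define $\tilde z_1=\mathcal Rg_1$ and $\tilde z_2=\mathcal R_\theta g_2$, where
$$g_1=\mathcal T(\rho+Km)+\mathcal Sv-\mathcal Tv,\qquad g_2=\mathcal T_\theta(w-Kz_2)+\mathcal S_\theta w-\mathcal T_\theta w.$$
The field $Km$ is harmonic inside $D^+$, so it is $O(e^{-4\mu t})$ in every $C^k(D)$. The field $w-Kz_2$ is generated by bounded vorticity at distance at least $\mu t-C$, so it is $O(e^{-\mu t})$ in every $C^k(D)$. Thus $v=O(e^{-\mu t})$ and $w=O(e^{-\nu_2t})$ in $C^{1,1/2}(D)$. Lemma 3 gives
$$\|g_1\|_{C^{1/2}}\le Ce^{-3\mu t/2},\qquad\|g_2\|_{C^{1/2}}\le Ce^{-\mu t}.$$
By Lemma 4, $\tilde z_1$ and $\tilde z_2$ satisfy (Z) when $t_0$ is large.

Fix $m_0\in C_c^\infty(\{|x_1+a|<3r/4,\ 0<x_2<d(t_0)/2\})$ with $0\le m_0\le\varepsilon$, and with $m_0=\varepsilon$ on the segment
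$$J=\{|x_1+a|\le r/2,\ x_2=d(t_0)/4\}.$$
Let $\tilde m$ be the transport of $m_0$, from time $t_0$, by the area-preserving flow of $u$.

## 6. The marker escapes

**Proposition 5.** For small $\varepsilon$ and large $t_0$, the function $\tilde m$ satisfies (M0)–(M3). Until its first exit from $Q$, every particle starting in $\operatorname{supp}m_0$ has height at most $d(t)$.

*Proof.* We follow such a particle $X(t)$ through four phases. It may remain in Phase I or II forever, and it may skip Phases II and III.

**Phase I: before the first exit from $Q$, at time $s_1$.** While $|X_1+a|\le r-\ell(t)$, apply (3) to $m\mathbf 1_{x_2\le d}$. By (M2), estimate (16) applies to the rest of $m$. Together with (11) and (14), this gives
$$\dot X_2\le-\big(\tfrac34\lambda-o(1)\big)X_2+C\varepsilon d(t).$$
At $X_2=d/2$ the right side is at most $-\frac\lambda2X_2<-40\mu X_2$, if $\varepsilon$ is small. So $X_2\le d/2$ during this time.

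Once $|X_1+a|=r-\ell(t)$, the particle exits laterally within time $C\ell(t)$, by (11). As long as $X_2\le d$, the log-Lipschitz bound gives $|\dot X_2|\le Ct\,d(t)$. The height therefore changes by at most $Ct\ell d=o(1)d$, while $d$ changes by a factor $1+o(1)$. Hence $X_2\le d(t)$ throughout Phase I.

A particle leaving to the left enters Phase IV. A particle leaving to the right enters Phase II.

**Phase II: in the corridor.** The particle can leave $R$ only through the top. Applying (16) to $m-m^\flat$, and using (14) and (15), we obtain
$$\dot Y\ge\tfrac\lambda2Y-|(Km^\flat)_2|.\tag{17}$$
Since $Y$ and $x_2$ are comparable on $R$,
$$Y(t)^{-1/2}\le e^{-\lambda(t-s_1)/4}Y(s_1)^{-1/2}+C\int_{s_1}^te^{-\lambda(t-t')/4}\big(x_2^{-3/2}|(Km^\flat)_2|\big)(t',X(t'))\,dt'.$$

Integrate this against $m_0\,dx$ over the particles that are in Phase II at time $t$. The speed is bounded. So the particles entering during $[t',t'+\delta]$ at heights in $[y,y+\delta]$ occupy area at most $C\delta^2$. The distribution of entry time and height therefore has density at most $C\varepsilon$, and it is supported in $\{y\le d(t')\}$. For the second term we use area preservation, $\tilde m\le\varepsilon$, (4) and (M3). The result is
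$$\int_{\rm II}\tilde m\,Y^{-1/2}dx\le C\varepsilon\int_{t_0}^te^{-\lambda(t-t')/4}\big(d(t')^{1/2}+e^{-20\mu t'}\big)dt'\le C\varepsilon e^{-20\mu t}.$$
Adding the particles in Phase I, we get
$$\int_{\rm I\cup II}\tilde m\,x_2^{-1/2}dx\le C\varepsilon e^{-20\mu t}.\tag{18}$$

**Phase III: along the separatrix and back through $Q$.** Suppose the particle reaches the top of $R$ at time $s$. Put $t_1=\max(s_1,s/2)$. By (15) and (17), for $t_1\le t\le s$,
$$X_2(t)\le C\big(e^{-\lambda|t-s|/2}+e^{-4\mu t}\big).\tag{19}$$
We use (19) if $t_1=s/2$, and the bound $X_2(s_1)\le d(s_1)$ otherwise. In both cases
$$|\psi(X(t_1))|\le CX_2(t_1)\le Ce^{-2\mu s}.\tag{20}$$

Let $g=\nabla^\perp\phi\cdot\nabla\psi$. On $\{|x_1|\le L\}$ we have $|g|+|\partial_1\psi|\le Cx_2$. There, (13) and (15) give
$$\frac d{dt}\psi(X)=e^{-\mu t}g(X)+O\big(e^{-\nu_1t}X_2+e^{-4\mu t}\big).\tag{21}$$
By (19)–(21), $|\psi(X(s))|\le Ce^{-\mu s}$. Hence $X(s)=\gamma(0)+o(1)$.

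Take $T$ so large that $\gamma(T)$ is interior to $Q$. Since $v=o(1)$ on $\{|x_1|\le L\}$, Gronwall's inequality gives
$$X(s+\tau)=\gamma(\tau)+o(1)\qquad\text{for }\max(-T,t_1-s)\le\tau\le T.$$
Because $X_2(t_1)=o(1)$, this forces $s-t_1>T$ when $t_0$ is large.

Let $t_2$ be the first exit time from $Q$ after $s+T$; Phase III ends then. On $[s+T,t_2]$ we have $\dot X_2\le-\frac\lambda2X_2+Ce^{-4\mu t}$. So (19) holds on all of $[t_1,t_2]$, with a constant independent of $T$, once $t_0$ is large depending on $T$.

Now integrate (21) from $t_1$, using (19) and (20). For $s+T\le t\le t_2$,
$$e^{\mu s}\psi(X(t))=\int_{-T}^Te^{-\mu\tau}g(\gamma(\tau))\,d\tau+O(e^{-\lambda T/4})+o(1).$$
By (8), we can fix $T$ and then take $t_0$ large so that
$$2\mathcal Me^{-\mu s}\le\psi(X(t))\le\tfrac12\mathcal Me^{-\mu s}<0.\tag{22}$$

Since $|\psi|\le Cx_2$, we conclude that $X_2(t)\ge ce^{-\mu s}>\ell(t)$ on $[s+T,t_2]$. The same holds on $[s,s+T]$, where $X$ is close to $\gamma([0,T])$. This lower bound contradicts (19) at $t=3s/2$, so $t_2<3s/2$.

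The flow enters $Q$ through its top, and $\psi\ge0$ on its right side. By (22), the particle therefore leaves through the left side, at height $o(1)$.

**Phase IV: departure.** The particle has left $Q$ to the left at height $o(1)$. By Gronwall's inequality it follows the orbit of $U$ along $x_2=0$, with $\dot X_1<0$, and reaches $x_1=-L$ within time $C$. From then on $\dot X_1\le-V/4$, by (14) and (15), if $\varepsilon$ is small.

**Verification of the conditions.** The four phases give (M0). A particle with $|X_1+a|<r$ is in Phase I or III, so it is below $d(t)$ or above $\ell(t)$. This is (M2). A particle with $X_1>-a$ and $X_2<\ell(t)$ is in Phase I or II, so (18) gives (M3) for small $\varepsilon$.

For (M1), let $s\le\infty$ be the time at which a particle ceases to be in Phase I or II. The particles with $s>t/2$ lie in $\{x_1<L\}$. Their mass is at most $Ce^{-10\mu t}$, by (18) at time $\max(t_0,t/2)$. The remaining particles enter Phase IV by time $3t/4$, so they satisfy $X_1(t)\le-Vt/20\le-10\mu t$. Hence
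$$\int\tilde me^{x_1}dx\le Ce^{-10\mu t}\le e^{-8\mu t}.\qquad∎$$

## 7. Proof of the theorem

**Existence.** Fix $\varepsilon$ and $t_0$ as above. The map $(z_1,z_2,m)\mapsto(\tilde z_1,\tilde z_2,\tilde m)$ sends $\mathcal K$ into itself.

Its image is relatively compact for locally uniform convergence. Indeed, $\tilde z_1=g_1+\mathcal TK\tilde z_1$ is uniformly Lipschitz by Lemma 3, and so is $\tilde z_2$. The velocities are uniformly bounded and log-Lipschitz, so the functions $\tilde m$ are uniformly Hölder on bounded time intervals.

The map is also continuous. If triples converge in $\mathcal K$, their velocities converge locally uniformly by (2). Their flows converge by Osgood's lemma, so $\tilde m$ and $g_j$ converge pointwise. By dominated convergence, $g_j$ converges in the weighted $L^2$ norm of Lemma 4, and hence so does $\tilde z_j$. Compactness upgrades these limits to locally uniform ones.

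The Schauder–Tychonoff theorem gives a fixed point. By (10), $\mathcal T(e^{-\mu t}\nabla^\perp\phi)=e^{-\mu t}\zeta$. With (13), the fixed point equations become
$$e^{-\mu t}\zeta+z_1=\mathcal Sv,\qquad z_2=\mathcal S_\theta w,\qquad m=\tilde m.$$
By Lemma 3, both cores are transported by $u$, and so is $m$. Thus (12) solves the Euler equation in the moving frame.

**Smoothness.** On $D$, the field $v-K\mathcal Sv$ is generated by the marker and the second core. It is $O(e^{-\mu t})$ in every $C^k(D)$. Suppose $\mathcal Sv=O(e^{-\mu t})$ in $C^{k,1/2}$, which holds for $k=0$. Schauder estimates give $v=O(e^{-\mu t})$ in $C^{k+1,1/2}(D)$, and Lemma 3 gives the same for $\mathcal Sv$. So the first core is smooth. The same argument, with rate $\nu_2$, applies to the second.

Therefore $\omega(t_0)$ is smooth and compactly supported in the interior of $\Sigma$. The usual bootstrap propagates smoothness: the flow is Hölder, so $\omega$ is Hölder, so $u$ and its flow are $C^{1,\alpha}$, and so on. The odd extension is a global smooth solution on $\mathcal C$ with compactly supported vorticity. Its velocity $K\omega$ in the rest frame has finite energy, by (2). It is the unique such solution with its initial data, by the standard energy estimate.

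**Growth.** For $y\in J$, let $X(t,y)$ be its trajectory and $s_1(y)\le\infty$ its first exit time from $Q$. Exits are transversal, so the map
$$y\mapsto X_1(\min(t,s_1(y)),y)$$
is continuous. By (11), for $t\ge t_0+C$ it takes the values $-a-r$ and $-a+r$ at the endpoints of $J$.

Consequently, for each $x_1\in(-a-r,-a+r)$, some particle from $J$ has abscissa $x_1$ and is still in Phase I. Its height is at most $d(t)$ and its vorticity is $\varepsilon$. On the other hand, $\omega(t,x_1,0)=0$. This gives $[\omega(t)]_{C^\alpha}\ge\varepsilon d(t)^{-\alpha}$. Hölder's inequality on each vertical segment gives
$$\|\partial_2\omega(t)\|_{L^p}\ge\varepsilon(2r)^{1/p}d(t)^{-(1-1/p)}.$$
Return to the rest frame and take $t_0+C$ as the initial time. The theorem follows with $\beta=40\mu$. ∎
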